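# Isoperimetric regions of typical metrics: all volumes and quadratic stability in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of any dimension, a generic metric has at most two isoperimetric regions of each volume. It has exactly one for all but countably many volumes. This also holds within every conformal class, and the bound two is optimal. For almost every metric, uniqueness at a prescribed volume fraction improves to the sharp quadratic isoperimetric inequality, and the constrained second variation is positive definite. No assumption is made on the singular set.

## 1. Results

Let $M^{n+1}$, $n\ge1$, be closed and connected, and let $\mathrm{Met}$ be its space of smooth metrics. Sets are identified modulo null sets. For $g\in\mathrm{Met}$ and $s\in(0,1)$ put
$$W(g,s)=\min\{P_g(F):V_g(F)=sV_g(M)\},$$
where $P_g$ is perimeter and $V_g$ is volume. Let $\mathcal I(g,s)$ be the set of minimizers. Let $H_E$ be the constant mean curvature of a minimizer $E$.

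### Previous results

Niu [N] proved that for each *fixed* $s$, a residual set of metrics has a unique minimizer, up to complement if $s=\frac12$. This covers countably many fractions at once. It gives no information on the remaining fractions and no stability estimate.

Chodosh, Engelstein and Spolaor [CES] proved the quadratic isoperimetric inequality for generic metrics and volumes when $n+1\le7$. They also showed that it can fail for a unique minimizer. Marshall-Stevens, Niu and Parise [MNP] proved generic smoothness and nondegeneracy when $n+1=8$. Generic nondegeneracy in higher dimensions is listed as open in [N].

For singular boundaries, a quadratic inequality is known for Euclidean area-minimizing cones [N2]. Strict stability is known to imply local unique minimality when the singularities are isolated and modelled on strictly stable, strictly minimizing regular cones [MN].

### Almost every metric

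Fix any sequence $f_j\in C^\infty(M)$ whose span is dense in $C^1(M)$. Following Aronszajn [A], call a set of metrics *negligible* if it lies in a union $\bigcup_j\mathcal N_j$ of Borel sets such that
$$\{t\in\mathbb R: e^{2tf_j}g\in\mathcal N_j\}\ \text{ is Lebesgue null for every } j \text{ and every } g\in \mathrm{Met}.$$
"Almost every metric" means every metric outside a negligible set.

Concretely, take any $g_0$, numbers $\kappa_j>0$ with $\sum\kappa_j\|f_j\|_{C^j}<\infty$, and independent variables $\xi_j$ uniform on $[-1,1]$. By Fubini's theorem, $\exp(2\sum\kappa_j\xi_jf_j)g_0$ almost surely avoids a given negligible set. Taking the $\kappa_j$ small shows that the complement of a negligible set is dense in every conformal class.

### New results

**Theorem 1 (all volumes).** *Let $D\subset(0,1)$ be a countable set containing $\frac12$. There is a $G_\delta$ set $\mathcal G\subset\mathrm{Met}$ with negligible complement, hence residual in $\mathrm{Met}$ and in every conformal class, such that every $g\in\mathcal G$ has the following properties.*

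*(a) $\#\mathcal I(g,s)\le2$ for every $s\in(0,1)$.*

*(b) For $s\ne\frac12$, the minimizer is unique if and only if $W(g,\cdot)$ is differentiable at $s$. In particular, it is unique for all but countably many $s$.*

*(c) The minimizer is unique for $s\in D\setminus\{\frac12\}$, and $\mathcal I(g,\frac12)=\{E,E^c\}$ for some $E$.*

Part (c) contains the main theorem of [N].

Call $(g,s)$ *quadratically stable* if the minimizer is unique (up to complement when $s=\frac12$) and there is $c>0$ such that
$$P_g(F)\ge W(g,s)+c\,\alpha(F)^2,\qquad \alpha(F):=\min_{E\in\mathcal I(g,s)}V_g(F\triangle E),\tag{1}$$
for all $F$ with $V_g(F)=sV_g(M)$.

**Theorem 2 (quantitative uniqueness).** *In every dimension:*

*(a) For each $s$, the pair $(g,s)$ is quadratically stable for almost every $g$.*

*(b) For almost every $g$, the pair $(g,s)$ is quadratically stable for almost every $s$.*

*(c) At such a pair, every smooth $u$ with compact support in the regular part of $\partial E$ and $\int_{\partial E} u=0$ satisfies*
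$$Q(u):=\int_{\partial E}|\nabla u|^2-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)u^2\ \ge\ 2c\Big(\int_{\partial E}|u|\Big)^2 .$$
*The exponent $2$ in (1) cannot be lowered.*

By (c), the constrained Jacobi form is nondegenerate in the following sense: if such functions $u_k$ converge to $u$ in $L^2$ and $Q(u_k)\to0$, then $u=0$.

**Theorem 3 (sharpness).** *There is an open subset of $\mathrm{Met}$, meeting every conformal class, in which every metric has at least two minimizers for some $s\in(0,\frac12)$.*

Thus uniqueness at all $s\neq\frac12$, which [N] leaves undecided, is not generic on any $M$.

Theorem 2 is a measure-theoretic statement. We do not claim that its exceptional set is meagre, or that the boundaries are smooth.

### Methods

As in [N], uniqueness comes from differentiability of a value function. Treating a whole family of problems through the singularities of a convex function is in the spirit of Bernard and Contreras [BC]. Theorem 2 uses the selection principle of Cicalese and Leonardi [CL].

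The main new ingredient is Proposition 9, an $L^1$ non-concentration estimate near an arbitrary singular set. Its proof uses Simon's idea [S] of blowing up the gap between nested boundaries to a positive Jacobi field.

## 2. Notation and standard facts

When $g$ is fixed we write $P(F)$ and $|F|=V_g(F)$. The perimeter measure is $\mu_F$ and the outer normal is $\nu_F$. For a smooth vector field $Y$ with flow $\phi_\tau$, the first variations are
$$P_F'(Y)=\int\big(\operatorname{div}Y-\langle\nabla_{\nu_F}Y,\nu_F\rangle\big)d\mu_F,\qquad V'_F(Y)=\int_F\operatorname{div}Y .$$
We use submodularity, $P(F\cup G)+P(F\cap G)\le P(F)+P(G)$, and the estimate
$$|\phi_\tau (F)\triangle F|\le|\tau|\int|Y|\,d\mu_F+o(\tau).\tag{2}$$
The open $\rho$-neighbourhood of a set $S$ is $U_\rho(S)$.

**(F1) Compactness** [N, Proposition A.1]. The function $W$ is continuous. If $(g_i,s_i)\to(g,s)$ and $E_i\in\mathcal I(g_i,s_i)$, then a subsequence converges strictly in $BV$ to some $E\in\mathcal I(g,s)$. Minimizers satisfy $P'_E=H_EV'_E$. Reshetnyak's continuity theorem therefore gives $\mu_{E_i}\rightharpoonup\mu_E$ and $H_{E_i}\to H_E$.

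**(F2) Rigidity** [N, proof of Proposition 3.5]. If $\mu_E=\mu_F$, then $P(E\triangle F)=0$, so $F\in\{E,E^c\}$.

**(F3) Almost minimizers** [T; Ma, Part III; Mo]. Call $F$ *$\Lambda$-minimal* if $P(F)\le P(F')+\Lambda|F\triangle F'|$ for all $F'$. Such a set has an open representative with $\mu_F=\mathcal H^n\llcorner\partial F$. For $x\in\partial F$ and small $r$, the measure $\mu_F(B_r(x))$ is comparable to $r^n$. The boundary is $C^{1,\beta}$ outside a closed singular set of dimension at most $n-7$. For isoperimetric regions, the regular part is smooth.

A sequence of $\Lambda$-minimal sets subconverges in $L^1$. The perimeter measures converge weakly and the boundaries converge in the Hausdorff sense. Near each regular point of the limit, the sets are eventually subgraphs converging in $C^{1,\beta}$. The same holds locally for blow-ups by factors tending to infinity, and then the limit minimizes perimeter in $\mathbb R^{n+1}$.

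**(F4) Differences of graphs.** Suppose two sequences as in (F3) have the same limit, with smooth regular part $\Gamma$. Suppose the first has bounded constant mean curvatures $H_i$, and the second satisfies
$$|P'(Y)-H_iV'(Y)|\le e_i\int|Y|\,d\mu\quad\text{for all }Y.$$
Over compact subsets of $\Gamma$, let $h_i$ be the difference of their normal graph functions. Subtracting the weak Euler–Lagrange equations gives, in coordinates,
$$\partial_k(a^{kl}\partial_lh_i+b^kh_i)+c^l\partial_lh_i+dh_i=O(e_i).$$
The coefficients are bounded in $C^{0,\beta}$ and converge to those of the Jacobi operator of $\Gamma$. Let $K\subset\operatorname{int}K'$ be compact subsets of $\Gamma$, with $K'$ compact. For large $i$, interior estimates [GT, Chapter 8] give
$$\|h_i\|_{C^{1,\beta}(K)}\le C(\|h_i\|_{L^1(K')}+e_i).$$
If $h_i\ge0$ and $\Gamma$ is connected, Harnack's inequality gives $\sup_Kh_i\le C(\inf_Kh_i+e_i)$.

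**(F5) Entire minimizers.** Let $E$ minimize perimeter in $\mathbb R^{n+1}$, with $\partial E\neq\emptyset$.

1. The regular part of $\partial E$ is connected [BG].
2. If $G\supset E$ also minimizes perimeter and $\partial G\cap\partial E\ne\emptyset$, then $G=E$. This is the strict maximum principle of [S], combined with item 1.
3. A smooth nonnegative superharmonic function $u$ on the regular part is $\mu_E$-integrable on every ball of $\mathbb R^{n+1}$. This follows from the weak Harnack inequality [BG, Theorem 6], as used in [S]. That inequality applies to the truncations $\min(u,k)$ because the singular set has zero $\mathcal H^{n-2}$-measure.

## 3. The value function

For a set $F$ with volume fraction $s_F=|F|/|M|$, and for $\lambda\in\mathbb R$, put
$$T_f(F,\lambda)=n\int f\,d\mu_F-(n+1)\lambda\int_M f\,(\chi_F-s_F)\,dV .$$
For an isoperimetric region write $T_f(E)=T_f(E,H_E)$.

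**Lemma 4.** *Fix a compact set of metrics, a smooth function $f$, a smooth vector field $X$ and $b>0$. There are $r,C>0$ with the following property. Let $g$ belong to the compact set, and suppose $P(F)\le b$ and $V_F'(X)\ge\frac12$. Put $\lambda=P'_F(X)/V_F'(X)$. Then, for $|t|+|s-s_F|\le r$,*
$$W(e^{2tf}g,s)\le P(F)+t\,T_f(F,\lambda)+\lambda|M|(s-s_F)+C\big(t^2+(s-s_F)^2\big).$$

*Proof.* Let $\phi_\tau$ be the flow of $X$. Let $\Pi(t,\tau)$ and $\Theta(t,\tau)$ be the perimeter and volume fraction of $\phi_\tau(F)$ in the metric $e^{2tf}g$. By the area formula, these functions are smooth near $0$, with derivatives bounded in terms of the data. Moreover,
$$\Pi=P(F)+tn\int f\,d\mu_F+\tau P'_F(X)+O(t^2+\tau^2),$$
$$|M|(\Theta-s_F)=t(n+1)\int f(\chi_F-s_F)\,dV+\tau V_F'(X)+O(t^2+\tau^2).$$
Since $V_F'(X)\geq\frac12$, the equation $\Theta=s$ has a solution $\tau=O(|t|+|s-s_F|)$. Substitute it into the first expansion. ∎

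**Lemma 5.** *For each $g$ and $f$, the function $w(t,s)=W(e^{2tf}g,s)$ is locally semiconcave on $\mathbb R\times(0,1)$. Every minimizer $E$ at $(t,s)$ gives the supergradient $(T_f(E),H_E|M|)$, computed in the metric $e^{2tf}g$.*

*Proof.* Let $(t,s)$ range over a compact rectangle. By (F1), the triples $(t,s,E)$ with $E$ minimizing form a compact set. Each admits a field $X$ with $V'_E(X)=1$. Hence finitely many fields suffice to achieve $V_E'(X)\ge\frac12$ for all triples.

Lemma 4 now applies with a uniform $C$. The continuous function $w-C(t^2+s^2)$ has a local affine upper support at every point, so it is concave. Lemma 4 also identifies the supergradient. ∎

In particular, $W(g,\cdot)$ is locally Lipschitz. Since perimeters are nonnegative, for each $(g,s)$ there is $\Lambda$ with
$$P(F)\ge W(g,s)-\Lambda\big||F|-s|M|\big|\quad\text{for all }F.\tag{3}$$
So every $E\in\mathcal I(g,s)$ is $\Lambda$-minimal.

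## 4. Proof of Theorem 1

**Lemma 6.** *Let $w$ be locally semiconcave on $\mathbb R\times(0,1)$. Consider the $t$ for which some superdifferential $\partial w(t,s)$ contains two distinct points with the same second coordinate. These $t$ form a Lebesgue null set.*

*Proof.* By a countable covering and subtraction of a quadratic, we may assume that $w$ is concave on a rectangle. Superdifferentials are convex. It therefore suffices to fix rationals $p<p'$ and consider the triples $(t,s,h)$ with $[p,p']\times\{h\}\subset\partial w(t,s)$.

For two such triples, concavity gives
$$(q-q')(t-t')+(h-h')(s-s')\le0\quad\text{for all }q,q'\in[p,p'].$$
With $z=s-h$ and $z'=s'-h'$, it follows that
$$(p'-p)|t-t'|\le-(h-h')(s-s')\le\tfrac14(z-z')^2 .$$
Divide a unit interval of values of $z$ into $k$ equal parts. The corresponding values of $t$ are covered by $k$ sets of diameter $O(k^{-2})$. Let $k\to\infty$. ∎

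Let $\mathcal N_j$ be the set of metrics $g$ for which at least one of the following holds.

(i) For some $s\in D$ there are $E,F\in\mathcal I(g,s)$ with $T_{f_j}(E)\ne T_{f_j}(F)$.

(ii) For some $s\in(0,1)$ there are $E_0,E_1,E_2\in\mathcal I(g,s)$ and $\theta\in[0,1]$ with
$$H_{E_0}=\theta H_{E_1}+(1-\theta)H_{E_2},\qquad T_{f_j}(E_0)\ne\theta T_{f_j}(E_1)+(1-\theta)T_{f_j}(E_2).$$

Fix $s$ in (i), restrict $s$ to $[\frac1k,1-\frac1k]$ in (ii), and require the unequal quantities to differ by at least $\frac1k$. By (F1), each resulting condition is closed. Hence $\mathcal N_j$ is $F_\sigma$.

Along a line $t\mapsto e^{2tf_j}g$, condition (i) makes $t$ a point of nondifferentiability of one of countably many semiconcave functions of one variable. So it holds for at most countably many $t$. Condition (ii) holds for a null set of $t$, by Lemmas 5 and 6. Thus $\mathcal G=\mathrm{Met}\setminus\bigcup_j\mathcal N_j$ is a $G_\delta$ set with negligible complement.

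Let $g\in\mathcal G$. The numbers $T_{f_j}(E)$ determine the signed measure
$$n\mu_E-(n+1)H_E(\chi_E-s)\,dV,$$
whose singular part is $n\mu_E$. The failure of (i), together with (F2), therefore gives (c). The failure of (ii) gives, for minimizers at any common fraction $s$,
$$H_{E_0}=\theta H_{E_1}+(1-\theta)H_{E_2}\ \Longrightarrow\ \mu_{E_0}=\theta\mu_{E_1}+(1-\theta)\mu_{E_2}.\tag{4}$$

Let $s\neq\frac12$. Taking $\theta=1$ in (4) shows that distinct minimizers have distinct mean curvatures. If there were three minimizers, we could label them so that (4) applies with $0<\theta<1$. Then
$$\chi_{\partial E_0}=\theta\chi_{\partial E_1}+(1-\theta)\chi_{\partial E_2}\qquad\mathcal H^n\text{-almost everywhere}.$$
This forces $\mu_{E_1}=\mu_{E_2}$, so $E_1=E_2$, a contradiction. Together with (c), this proves (a).

If $W(g,\cdot)$ is differentiable at $s\ne\frac12$, then all minimizers have the same mean curvature by Lemma 5. Hence there is only one.

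Conversely, suppose that $E$ is the only minimizer. By semiconcavity, the one-sided derivatives at $s$ are the limits of $H_{E_i}|M|$, where $E_i\in\mathcal I(g,s_i)$ and $s_i\to s^\pm$. By (F1), both limits equal $H_E|M|$. A semiconcave function of one variable has at most countably many corners, so (b) follows. ∎

## 5. Non-concentration near the singular set

In this section $g$ is any metric and $E$ is any isoperimetric region. Let $\Sigma=\partial E$, let $S$ be its singular set, and put
$$\sigma=\mu_E,\qquad H=H_E,\qquad J(F)=P(F)-H|F|,\qquad J'_F=P_F'-HV_F'.$$
Then $J'_E=0$. Choose a small ball $B$ about a regular point, in which the signed distance to $\Sigma$ is smooth. Let $N$ be its gradient, so that $N=\nu_E$ on $\Sigma\cap B$. Fix a field $X$ compactly supported in $B$ with $V_E'(X)=1$.

We first record a comparison. If $G$ is $\Lambda$-minimal, $F$ has finite perimeter and $\zeta\ge0$ is smooth, then
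$$\int\zeta\,d\mu_G\le\int\zeta\,d\mu_F+\int_{F\triangle G}(|\nabla\zeta|+\Lambda\zeta)\,dV.\tag{5}$$
Indeed, replace $G$ by $F$ inside $\{\zeta>t\}$. For almost every $t>0$ this gives
$$\mu_G(\zeta>t)\le\mu_F(\zeta>t)+\mathcal H^n\big((F\triangle G)\cap\{\zeta=t\}\big)+\Lambda\big|(F\triangle G)\cap\{\zeta>t\}\big|.$$
Integrating in $t$ and using the coarea formula proves (5).

If both sets are $\Lambda$-minimal, apply (5) in both directions to $f+\|f\|_\infty$ and to constants. This gives, for smooth $f$,
$$\Big|\int f\,d(\mu_F-\mu_G)\Big|\le C\|f\|_{C^1}|F\triangle G|.\tag{6}$$

**Lemma 7.** *There are constants $C,C_1$ such that, with $\delta=|F\triangle E|$:*

*(a) if $J(F)\le J(E)+\delta$, then $|J_F'(X)|\le C\delta$;*

*(b) every $F$ satisfies $J(F)\ge J(E)-C_1\delta^2$.*

*Proof.* (a) The hypothesis gives $P(F)-P(E)\le C\delta$. Take $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\operatorname{spt}X$. Applying (5) to $E$ and $1-\zeta$ gives $\int\zeta\,d(\mu_F-\mu_E)\le C\delta$. We also have
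$$\tfrac12\int\zeta|\nu_F-N|^2d\mu_F=\int\zeta\,d\mu_F-\int_F\operatorname{div}(\zeta N),$$
and this expression vanishes for $F=E$. Subtracting yields $\int\zeta|\nu_F-N|^2d\mu_F\le C\delta$.

For unit vectors $\nu$ put $q(x,\nu)=\operatorname{div}X-\langle\nabla_\nu X,\nu\rangle$. Let $Y(x)$ be the sum of $q(x,N)N$ and the spherical gradient of $q(x,\cdot)$ at $N$. This is a smooth field supported in $\operatorname{spt}X$. Taylor's theorem on the sphere gives
$$|q(x,\nu)-\langle Y,\nu\rangle|\le C\zeta|\nu-N|^2.$$
Hence $P'_F(X)=\int_F\operatorname{div}Y+O(\delta)$, while $P'_E(X)=\int_E\operatorname{div}Y$. So $P_F'(X)-P'_E(X)=O(\delta)$. The same bound for $V'$ is immediate, and (a) follows.

(b) We may assume $J(F)\le J(E)$. By (3), $J(F)-J(E)\ge-(\Lambda+|H|)\delta$, so we may also assume that $\delta$ is small. Then $V_F'(X)\ge\frac12$, and the flow of $X$ satisfies $|\phi_\tau(F)|=|E|$ for some $\tau=O(\delta)$. By minimality of $E$ and part (a),
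$$J(E)\le J(\phi_\tau (F))\le J(F)+|\tau||J_F'(X)|+C\tau^2\le J(F)+C_1\delta^2.\qquad∎$$

Say that measures $\omega_i$ of bounded mass *do not concentrate on $S$* if every subsequential weak limit gives $S$ measure zero. By a diagonal argument, this is equivalent to $\omega_i(U_{\rho_i}(S))\to0$ for every sequence $\rho_i\to0$.

**Lemma 8.** *Let $G_i\supset E$ be $\Lambda'$-minimal for a fixed $\Lambda'$. Suppose that $0<\delta_i\to0$ and*
$$|G_i\setminus E|\le\delta_i,\qquad |J'_{G_i}(Y)|\le\delta_i\int|Y|\,d\mu_{G_i}\quad\text{for all }Y.$$
*Then the measures $\delta_i^{-1}\chi_{G_i\setminus E}\,dV$ do not concentrate on $S$.*

*Proof.* We may assume $S\ne\emptyset$, so $n\ge7$. Put $\Omega_i=G_i\setminus E$ and $d_i(y)=\operatorname{dist}(y,\partial G_i)$ for $y\in\Sigma$.

**Step 1: a typical width of the gap.** Fix $c_0,r_0>0$ such that $\sigma(B_r(x))\ge3c_0r^n$ for $x\in\Sigma$ and $r\le r_0$. Define
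$$a_i(x,r)=\min\{a\ge0:\sigma(B_r(x)\cap\{d_i>a\})\le c_0r^n\}.$$
Call $Z\subset\Sigma\cap B_r(x)$ *large* if $\sigma(B_r(x)\setminus Z)\le c_0r^n/2$. For large $Z$,
$$\inf_Zd_i\le a_i(x,r)\le\frac2{c_0r^n}\int_Zd_i\,d\sigma.\tag{7}$$
The first inequality holds because $Z\cap\{d_i\le a_i(x,r)\}$ has positive measure. The second is Chebyshev's inequality.

Set
$$A_i=\sup_{x\in\Sigma,\ 0<r\le r_0}\frac{|\Omega_i\cap B_r(x)|}{r^n\,(a_i(x,r)+\delta_i)}.$$
The quotient is at most
$$\min\Big\{r^{-n},\ \frac{Cr}{a_i(x,r)+\delta_i}\Big\},\tag{8}$$
so each $A_i$ is finite. Steps 2 and 3 show that the $A_i$ are bounded.

**Step 2: blow-up.** Suppose that $A_i\to\infty$ along a subsequence. Choose $(x_i,r_i)$ with quotient at least $A_i/2$. By (8),
$$r_i\to0,\qquad b_i:=\frac{a_i(x_i,r_i)+\delta_i}{r_i}\to0 .$$
Rescale lengths by $r_i^{-1}$ in normal coordinates at $x_i$, and mark rescaled objects with a tilde. Since $\delta_i/r_i\le b_i$,
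$$|\tilde\Omega_i\cap B_1|\ge\tfrac12A_ib_i,\qquad|\tilde\Omega_i\cap B_\rho(z)|\le A_i\rho^n\big(\tilde a_i(z,\rho)+b_i\big)\tag{9}$$
for $z\in\tilde\Sigma_i$, $\rho\le1$ and large $i$.

By (F3), a subsequence of the rescalings of $E$ and $G_i$ converges to entire minimizers $E_\infty\subset G_\infty$. Here $0\in\Sigma_\infty:=\partial E_\infty$. Let $S_\infty$ be the singular set of $\Sigma_\infty$.

The set $S_\infty$ is closed and $\mathcal H^n$-null, and the perimeter measures converge. Consequently, in balls of any fixed radius with convergent centres on $\tilde\Sigma_i$, deleting a sufficiently small fixed neighbourhood of $S_\infty$ from $\tilde\Sigma_i$ leaves a large set for all large $i$.

Apply this observation and (7) in $B_1$. We obtain points $y_i\in\tilde\Sigma_i$ with $\tilde d_i(y_i)\le b_i$, subconverging to a regular point of $\Sigma_\infty$. That point lies on $\partial G_\infty$. Hence $G_\infty=E_\infty$ by (F5).

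We can now use (F4) on the connected manifold $\Sigma_\infty\setminus S_\infty$. The difference $h_i$ of the graph functions is nonnegative. It is locally comparable to $\tilde d_i$, within a factor $2$ for large $i$, because both graphs tend to zero in $C^1$. The error term is
$$e_i=r_i\delta_i\le r_i^2b_i=o(b_i).$$
Harnack's inequality, starting from $y_i$, bounds $h_i/b_i$ on compact sets. A subsequence therefore converges in $C^1_{\rm loc}$ to a function $u\ge0$ with $\Delta u+|\mathrm{II}|^2u=0$. By (F5), $u$ is integrable on bounded subsets of $\Sigma_\infty$.

**Step 3: absorption.** For small $\rho$ put $O_\rho=U_\rho(S_\infty\cap\overline B_2)$. For large $i$, the set $\tilde\Omega_i\cap B_1\setminus O_\rho$ lies between the two graphs over a fixed compact subset of the regular part. Thus
$$|\tilde\Omega_i\cap B_1\setminus O_\rho|\le C_\rho b_i.\tag{10}$$

Choose a maximal $\rho$-separated set $\{z_l\}$ in $S_\infty\cap\overline B_2$, and points $z_{l,i}\in\tilde\Sigma_i$ tending to $z_l$. For large $i$, the balls $B_{3\rho}(z_{l,i})$ cover $O_\rho$. Apply the second inequality in (7), with large sets chosen as in Step 2. This gives
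$$\limsup_i\frac{\tilde a_i(z_{l,i},3\rho)}{b_i}\le C\rho^{-n}\int_{\Sigma_\infty\cap B_{4\rho}(z_l)}u,$$
with $C$ independent of $\rho$.

The balls $B_{4\rho}(z_l)$ have bounded overlap, and each contains area at least $c_0\rho^n$ of $\Sigma_\infty$. Sum the second inequality in (9) over the covering, add (10), and divide by $A_ib_i$. Since $C_\rho/A_i\to0$, we get
$$\frac12\le C\int_{\Sigma_\infty\cap O_{4\rho}}(u+1)\,d\mathcal H^n .$$
The right side tends to zero as $\rho\to0$. This contradiction shows that $A_i\le A$ for some constant $A$.

**Step 4: conclusion.** Pass to a subsequence with $\delta_i^{-1}\chi_{\Omega_i}dV\rightharpoonup\omega$. Let $x\in S$ and $r\le r_0$. Choose a large compact set $Z\subset\Sigma\cap B_r(x)\setminus S$.

Near $Z$, the boundary $\partial G_i$ is a normal graph over $\Sigma$. Its height tends to zero and is at least $d_i$. Hence, for large $i$, we have $\int_Zd_i\,d\sigma\le2|\Omega_i\cap Z'|$ with a fixed compact set $Z'\subset B_r(x)\setminus S$. By (7) and $A_i\le A$,
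$$\omega(B_r(x))\le CA\big(\omega(B_r(x)\setminus S)+\sigma(B_r(x))\big).$$
Cover $S$ by such balls with bounded overlap. Then
$$\omega(S)\le CA\big(\omega(U_r(S)\setminus S)+\sigma(U_r(S))\big),$$
and the right side tends to zero as $r\to0$. ∎

We now remove both the inclusion and the minimality assumptions on the competitors.

**Proposition 9.** *Suppose that $0<\delta_i=|F_i\triangle E|\to0$ and $J(F_i)\le J(E)+\delta_i^2$. Then the measures $\delta_i^{-1}\chi_{F_i\triangle E}\,dV$ do not concentrate on $S$.*

*Proof.* Let $\rho_i\to0$ and $U_i=U_{\rho_i}(S)$. Fix $K\geq1$ and put $L=C_1+1$. By the direct method, choose $G_i$ minimizing
$$\Psi_i(G)=J(G)-J(E)+L|G\setminus E|^2-K\delta_i|(G\setminus E)\cap U_i|$$
among sets $G\supset E$. Put $\gamma_i=|G_i\setminus E|$. Comparison with $E$ and Lemma 7(b) give
$$0\ge\Psi_i(G_i)\ge\gamma_i^2-K\delta_i|(G_i\setminus E)\cap U_i|.\tag{11}$$
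In particular $\gamma_i\le K\delta_i$.

Let $G'$ be any set of finite perimeter, and put $\eta=|G'\triangle G_i|$. Both $|E\setminus G'|$ and $|(G'\cup E)\triangle G_i|$ are at most $\eta$. Submodularity and Lemma 7(b) give
$$J(G'\cup E)\le J(G')+J(E)-J(G'\cap E)\le J(G')+C_1\eta^2 .$$
Comparing $G_i$ with $G'\cup E$ therefore yields
$$J(G_i)\le J(G')+(2L+1)K\delta_i\,\eta+(L+C_1)\eta^2 .$$
Since $\eta\le|M|$, the $G_i$ are $\Lambda'$-minimal for a fixed $\Lambda'$. Taking $G'=\phi_\tau(G_i)$ and using (2) gives
$$|J'_{G_i}(Y)|\le(2L+1)K\delta_i\int|Y|\,d\mu_{G_i}.$$

Lemma 8 applies with $(2L+1)K\delta_i$ in place of $\delta_i$. Thus $|(G_i\setminus E)\cap U_i|=o(\delta_i)$, and (11) gives $\min\Psi_i\ge-o(\delta_i^2)$.

Submodularity and Lemma 7(b) also give $J(F_i\cup E)-J(E)\le L\delta_i^2$. The inequality $\Psi_i(F_i\cup E)\ge-o(\delta_i^2)$ now implies
$$\limsup_i\frac{|(F_i\setminus E)\cap U_i|}{\delta_i}\le\frac{2L}K .$$
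Let $K\to\infty$. The same argument for $E^c$ and $F_i^c$ treats $E\setminus F_i$. ∎

## 6. Proof of Theorem 2

The following criterion involves only the value function.

**Proposition 10.** *Fix $(g,s)$. Suppose that for every $j$ there are $p_j\in\mathbb R$ and $k_j>0$ with*
$$W(e^{2tf_j}g,s)\ge W(g,s)+p_jt-k_jt^2\quad\text{for all sufficiently small }|t|.\tag{12}$$
*Then $(g,s)$ is quadratically stable.*

*Proof.* By (12) and Lemma 4, every minimizer $E$ satisfies $T_{f_j}(E)=p_j$ for all $j$. As in Section 4, this determines $\mu_E$. So the minimizer is unique, up to complement when $s=\frac12$. In particular, $|H_E|$ does not depend on the minimizer.

Write $W=W(g,s)$ and $m=s|M|$. Suppose that (1) fails for every $c>0$.

**Step 1: selection.** Let $\varepsilon_i\downarrow0$ and $\Lambda_1=\Lambda+|H_E|+1$, with $\Lambda$ from (3). Choose $F_i$ minimizing
$$P(F)+\Lambda_1\big||F|-m\big|-\varepsilon_i\alpha(F)^2$$
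among all sets. The minimum is less than $W$, because (1) fails. By (3),
$$\delta_i:=\alpha(F_i)>0,\qquad\big||F_i|-m\big|\le\varepsilon_i\delta_i^2,\qquad P(F_i)\le W+\varepsilon_i\delta_i^2 .$$
A subsequence therefore converges to a minimizer, which we call $E$. For large $i$ we have $\delta_i=|F_i\triangle E|\to0$. Since $\alpha^2$ is Lipschitz in $L^1$, the $F_i$ are $\Lambda'$-minimal for a fixed $\Lambda'$.

Use the notation of Section 5 for this $E$. We have $V'_{F_i}(X)\to1$, and Lemma 7(a) gives
$$\lambda_i:=P'_{F_i}(X)/V'_{F_i}(X)=H+O(\delta_i).\tag{13}$$
If $|F_i|\ne m$, varying $F_i$ along $\pm X$ gives $|\lambda_i|=\Lambda_1+O(\varepsilon_i\delta_i)$. This contradicts (13) for large $i$. Hence $|F_i|=m$.

For any field $Y$ put $Y_0=Y-\big(V'_{F_i}(Y)/V'_{F_i}(X)\big)X$. Its flow changes $|F_i|$ by $O(\tau^2)$. Minimality of $F_i$ and (2) give
$$|P'_{F_i}(Y)-\lambda_iV'_{F_i}(Y)|=|P'_{F_i}(Y_0)|\le2\varepsilon_i\delta_i\int|Y_0|\,d\mu_{F_i}.$$
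Since $|V'_{F_i}(Y)|\le\int|Y|\,d\mu_{F_i}$, combining this with (13) yields
$$|J'_{F_i}(Y)|\le C\delta_i\int|Y|\,d\mu_{F_i}.\tag{14}$$

**Step 2: a nonzero limit.** Over each compact subset of $\Sigma\setminus S$, the boundary $\partial F_i$ is eventually the normal graph of a function $u_i$ with $L^1$-norm at most $2\delta_i$. By (14) and (F4), a subsequence of $u_i/\delta_i$ converges in $C^1_{\rm loc}(\Sigma\setminus S)$ to a function $u$.

On $M\setminus S$, the probability measures $\delta_i^{-1}\chi_{F_i\triangle E}\,dV$ converge to $|u|\sigma$. By Proposition 9, no mass is lost on $S$. Therefore
$$\int|u|\,d\sigma=1.\tag{15}$$

**Step 3: the limit vanishes.** Define linear functionals on $C^\infty(M)$ by
$$\ell_i(f)=\delta_i^{-1}\big(T_f(F_i,\lambda_i)-T_f(E)\big).$$
Explicitly,
$$\begin{aligned}\delta_i\ell_i(f)={}&n\int f\,d(\mu_{F_i}-\mu_E)-(n+1)\lambda_i\int f(\chi_{F_i}-\chi_E)\,dV\\&-(n+1)(\lambda_i-H)\int f(\chi_E-s)\,dV.\end{aligned}\tag{16}$$
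By (6) and (13), $|\ell_i(f)|\le C\|f\|_{C^1}$.

Fix $j$. Lemma 4 applied to $F_i$, together with (12), gives
$$0\le\varepsilon_i\delta_i^2+t\,\delta_i\ell_i(f_j)+C_j't^2 .$$
Both $C_j'$ and the interval of admissible $t$ are independent of $i$. Taking $t=\pm\sqrt{\varepsilon_i}\,\delta_i$ shows that $\ell_i(f_j)\to0$. By density and the uniform bound, $\ell_i(f)\to0$ for every smooth $f$.

Let $\psi\in C_c^\infty(\Sigma\setminus S)$. In Fermi coordinates $(x,r)$ along $\Sigma\setminus S$, take $f=r\psi(x)$, cut off in a thin tubular neighbourhood of $\operatorname{spt}\psi$. Add a multiple of a bump function compactly supported in the open set $E$, chosen so that $\int f(\chi_E-s)\,dV=0$. For large $i$, the support of the bump meets neither $\partial F_i$ nor $F_i\triangle E$.

In (16), the third term is now zero and the second is $O(\delta_i^2)$. The first is $n\int\psi u_i\,d\sigma+o(\delta_i)$. Hence
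$$0=\lim_i\ell_i(f)=n\int\psi u\,d\sigma .$$
Since $\psi$ is arbitrary, $u=0$. This contradicts (15). ∎

*Proof of Theorem 2.* Let $\mathcal B_j$ be the set of pairs $(g,s)$ for which (12) fails for the index $j$. Its complement is the union over $k\in\mathbb N$ of the closed sets on which (12) holds for $|t|\le\frac1k$, with $k_j=k$ and some $p_j\in[-k,k]$. So $\mathcal B_j$ is Borel.

A semiconcave function of one variable has a second-order expansion almost everywhere. By Lemma 5, the set $\{t:(e^{2tf_j}g,s)\in\mathcal B_j\}$ is therefore null for every $g$ and $s$. Proposition 10 now gives (a).

For (b), consider the Borel set of metrics $g$ for which $\{s:(g,s)\in\mathcal B_j\}$ has positive measure. By Fubini's theorem in $(t,s)$, it meets every line $t\mapsto e^{2tf_j}g$ in a null set. The union of these sets over $j$ is negligible. Outside this union, Proposition 10 applies for almost every $s$.

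For (c), a function $u$ as in the statement generates a volume-preserving family $F_\tau$ of compactly supported normal graphs of height $\tau u+O(\tau^2)$. The second variation formula gives
$$P(F_\tau)-P(E)=\tfrac12\tau^2Q(u)+o(\tau^2),\qquad\alpha(F_\tau)=|\tau|\int|u|\,d\sigma+o(\tau).$$
Substituting into (1) proves the inequality for $Q$. The same expansions exclude any exponent below $2$. ∎

## 7. Proof of Theorem 3

Fix a metric $g_0$ and three disjoint closed coordinate balls $K_1,K_2,K_3$. For $\eta\in(0,\frac14)$, choose a metric $h$ conformal to $g_0$ which is a constant multiple of $g_0$ on each ball and gives them volumes $1$, $1+\eta$ and $3$. The restrictions of $h$ to $K_1$ and $K_3$ do not depend on $\eta$.

Put $v(F)=V_h(F\cap K_1)$. By the relative isoperimetric inequality, there is $c_*>0$, independent of $\eta$, such that every set with $v(F)=\frac12$ has $h$-perimeter at least $c_*$ in $\operatorname{int}K_1$. Fix $\eta$ so small that every volume in $(0,2\eta]$ is enclosed by a ball in $\operatorname{int}K_3$ of perimeter less than $c_*/2$.

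Let $\varphi\ge0$ be smooth with zero set $K_1\cup K_2\cup K_3$, and put $g_k=e^{-2k\varphi}h$. Take slightly larger balls $K_1'$ and $K_2'$ around $K_1$ and $K_2$, disjoint from each other and from $K_3$. As $k\to\infty$, their $g_k$-perimeters tend to $0$, and their volumes tend to $1$ and $1+\eta$. Let $s^-$ and $s^+$ be their volume fractions for $g_k$. For large $k$ we have $s^-<s^+<\frac12$, and we claim:

1. Every minimizer at $s^-$ has $v>\frac12$, and every minimizer at $s^+$ has $v<\frac12$.
2. No minimizer at any $s\in[s^-,s^+]$ has $v=\frac12$.

For claim 1, the perimeters of these minimizers tend to zero, and so does the volume outside $K_1\cup K_2\cup K_3$. Their intersections with $K_1\cup K_2\cup K_3$ therefore subconverge to a union of some of the three balls. This union has volume $1$ at $s^-$ and $1+\eta$ at $s^+$. It must be $K_1$ and $K_2$, respectively.

For claim 2, the union of $K_1'$ with a small ball in $K_3$ is a competitor with perimeter less than $c_*$.

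Fix such a $k$ and the corresponding fractions $s^\pm$. By (F1), both claims persist for all metrics $g$ in an open neighbourhood of $g_k$. For such $g$, consider the sets
$$\{s\in[s^-,s^+]:\text{some minimizer has }v\ge\tfrac12\},\qquad\{s\in[s^-,s^+]:\text{some minimizer has }v\le\tfrac12\}.$$
They are closed by (F1), nonempty by claim 1, and cover the interval. Hence they intersect. By claim 2, at a common point there is one minimizer with $v>\frac12$ and another with $v<\frac12$.

The union of these neighbourhoods over all $g_0$ is the required open set. ∎
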